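\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title[Spanning trees and the matroid parity polytope]{Spanning trees of 3-uniform hypergraphs and the linear matroid parity polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The forests of a 3-uniform hypergraph (3-graph) are the matchings of a family of lines in a vector space, and Lov\'asz's theorem on linear matroid parity gives the largest size of such a matching. We prove a weighted form of this theorem and deduce a complete description by linear inequalities of the linear matroid parity polytope, over an arbitrary field. The inequalities are indexed by rooted trees of interlacing flags of subspaces. We show that facets can have exponentially large coefficients, already for 3-graphs.

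We also bound the codimension of the faces of the polytope, and use this to prove a lower bound of van der Waerden type on the number of parity bases. It follows that a 3-graph on $2n+1$ vertices in which each pair lies in at least $m\geq 1$ triples has at least $(cmn)^n$ spanning trees. This is best possible up to the value of the absolute constant $c$, and answers a question of Goodall and de Mier.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spanning trees, matchings and their polytopes}

In this paper we determine the convex hull of the spanning trees of a 3-uniform hypergraph, or \emph{3-graph}, and use it to estimate how many spanning trees there are. Our starting point is the work of Goodall and de Mier~\cite{GM}, who developed the analogy between spanning trees of 3-graphs and perfect matchings of graphs. Their first two open problems ask for a characterization of the 3-graphs that have a spanning tree, and for a lower bound on the number of spanning trees in terms of degrees and multiplicities. For the second they point to Schrijver's bound for regular bipartite graphs~\cite{Sch98}.

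For graphs, Edmonds' description of the matching polytope~\cite{E65} is the natural setting for both questions. The corresponding setting for 3-graphs is linear matroid parity. Here one is given a family of two-dimensional subspaces of a vector space, called lines, and a matching is a subfamily whose sum is direct. Matchings of graphs, common independent sets of two matrices and forests of 3-graphs are all of this form. Lov\'asz~\cite{L80} found a min--max formula for the largest size of a matching, and this settles the question of existence. In the first two examples the convex hull of the matchings is also known~\cite{E65,E70}. For lines in general, and for 3-graphs in particular, it has remained an open problem to describe this \emph{matroid parity polytope}; see for instance~\cite[Section~2.2]{OS}.

Vande Vate~\cite{VV} introduced a half-integral relaxation of the polytope, over which Gijswijt and Pap~\cite{GP} showed how to optimize. Kaparis, Letchford and Mourtos~\cite{KLM} described the polytope for laminar matroids, where it is affinely congruent to a perfect $b$-matching polytope. Iwata and Kobayashi~\cite{IK} gave a polynomial-time algorithm for weighted linear matroid parity. Their algorithm certifies the optimality of the solution it finds but, as they point out, it comes with neither an explicit linear programming formulation nor a min--max formula. Another algorithm was announced by Pap~\cite{Pap}. We know his work only in outline. As we understand it, it uses chains of subspaces and a linear program with auxiliary variables, and it should be regarded as the closest precursor of what follows.

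We prove a min--max formula for the largest weight of a matching, and obtain from it a linear description of the polytope in its own variables. Each inequality comes from a rooted tree whose nodes carry flags of subspaces, the flag of a child interlacing that of its parent. Its coefficients and right-hand side are read off from dimensions of subspaces, and its validity is a short dimension count. Edmonds' inequalities, those of Vande Vate and those behind Lov\'asz's formula all come from trees of depth at most one. No description with bounded coefficients is possible: we exhibit 3-graphs with a facet whose coefficients are the Fibonacci numbers.

The proof has the same outline as the inductive proof of the Cunningham--Marsh formula for graphs (see~\cite{CM} and~\cite[Chapter~25]{Sch03}), with the role of Gallai's lemma taken by a splitting theorem for a module over a power series ring. The generic skew-symmetric matrix that we use is due to Lov\'asz~\cite{L79}, and its weighted version to Camerini, Galbiati and Maffioli~\cite{CGM}. For 3-graphs it is the matrix of Masbaum and Vaintrob~\cite{MV}. Geelen and Iwata~\cite{GI} derived the unweighted formula from generic matrices, and Hirai~\cite{Hirai} used lattices over valuation rings to bound degrees of determinants.

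We then turn to counting. Anari, Oveis Gharan and Vinzant~\cite{AOV} showed that the number of common bases of two matroids is determined, up to a factor exponential in the rank, by maximizing an entropy function over their convex hull. Their conjecture that the same holds for perfect matchings of graphs was proved recently in~\cite{OAI}, by way of a bound on the codimension of faces. We prove such a bound for every linear matroid parity polytope, which allows the counting theorem to be extended to this generality. As an application we determine, up to a factor $\ee^{O(n)}$, the least number of spanning trees of a 3-graph on $2n+1$ vertices with given minimum multiplicity. For a Steiner triple system on $v$ points the lower bound is $(v/3\ee^2)^{(v-1)/2}$, where~\cite{GM} gave $\Omega((v/6)^{v/12})$.

\subsection{Outline of the paper}

Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:flag} we define flag trees, state the min--max formula (Theorem~\ref{thm:main}) and the description of the polytope (Corollary~\ref{cor:polytope}), and show that the inequalities are valid. Section~\ref{sec:proof} constructs an optimal flag tree. It does not assume Lov\'asz's theorem.

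In Section~\ref{sec:faces} we give the facets with large coefficients (Theorem~\ref{thm:fib}) and bound the codimension of faces (Theorem~\ref{thm:face}). Section~\ref{sec:count} contains the bounds for parity bases (Theorem~\ref{thm:entropy}) and for spanning trees (Theorem~\ref{thm:mult}). We end in Section~\ref{sec:open} with three open problems.

\section{Notation and terminology}\label{sec:notation}

Let $W$ be a finite-dimensional vector space over a field $F$, and let $(\ell_e:e\in E)$ be a finite family of \emph{lines}, that is, of two-dimensional subspaces of $W$. For $B\subseteq E$ put $\spn{B}=\sum_{e\in B}\ell_e$. The set $B$ is a \emph{matching} if $\dim\spn{B}=2|B|$, and a \emph{parity base} if moreover $\spn{B}=W$. The \emph{matroid parity polytope} $P\subseteq\mathbb{R}^E$ is the convex hull of the incidence vectors of the matchings. It contains the origin and the unit vectors, so it has full dimension. The convex hull $Q$ of the parity bases is the face of $P$ on which $\sum_e x_e=\frac12\dim W$. We write $w(B)=\sum_{e\in B}w_e$, and $B+e$, $B-e$ for adding and removing an element. Logarithms are natural.

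A 3-graph $H=(V,\Delta)$ has a set $\Delta\subseteq\binom{V}{3}$ of \emph{triples}, written $abc$. The \emph{multiplicity} of a pair of vertices is the number of triples containing it. A set of triples is a \emph{forest} if replacing each triple $abc$ by the two edges $ab$, $ac$ gives a multigraph without cycles. A \emph{tree} $T$ is a connected forest, with vertex set $V(T)$, and it is \emph{spanning} if $V(T)=V$. A single vertex counts as a tree with no triples. Once a tree is rooted at a vertex, each triple has a \emph{parent}, its vertex nearest the root, and two \emph{children}. The pairs of children partition the vertices other than the root. A \emph{star} is a tree whose triples share a vertex, its centre.

To $H$ we associate the space $W$ of vectors in $F^V$ with coordinate sum zero, and to the triple $abc$ the line spanned by $a-b$ and $a-c$. Whatever the field, the matchings are then the forests of $H$ and the parity bases are its spanning trees.

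\section{Flag trees and the matroid parity polytope}\label{sec:flag}

\subsection{The min--max formula}

A \emph{flag} $K$ is a sequence $K^0\supseteq K^1\supseteq\cdots$ of subspaces of $W$ that is eventually zero. Repetitions are allowed. The \emph{height} of a subspace $X\subseteq K^0$ is
$$h_K(X)=\sum_{j\geq 1}\dim (X\cap K^j).$$
A flag $L$ \emph{interlaces} $K$ if $K^{j+1}\subseteq L^j\subseteq K^j$ for all $j\geq 0$. In this case we put
$$r(K,L)=\sum_{j\geq 0}\dim (L^j/K^{j+1}).$$

\begin{dfn}
A \emph{flag tree} $\cK$ is a finite rooted tree, in the sense of ordinary graphs, with a flag $K_\alpha$ at each node $\alpha$, such that $K_\beta$ interlaces $K_\alpha$ whenever $\beta$ is a child of $\alpha$. If $K$ is the flag at the root, we put
$$b(\cK)=\sum_{\beta\text{ child of }\alpha}\Big\lfloor \frac{r(K_\alpha,K_\beta)}{2}\Big\rfloor,\qquad c(\cK)=\sum_{j\geq1}\dim K^j+b(\cK),$$
the first sum being over all edges of the tree. For a line $\ell\subseteq K^0$ we put
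$$a_\cK(\ell)=\max\{\depth(\alpha)+h_{K_\alpha}(\ell):\ \ell\subseteq K_\alpha^0\},$$
where the root has depth $0$. If $K^0=W$ we speak of a flag tree \emph{on $W$}.
\end{dfn}

\begin{thm}\label{thm:main}
For any family of lines in $W$ and any $w\in\mathbb{Z}^E$, the maximum of $w(B)$ over matchings $B$ is equal to the minimum of $c(\cK)$ over flag trees $\cK$ on $W$ such that $a_\cK(\ell_e)\geq w_e$ for all $e\in E$.
\end{thm}

\begin{cor}\label{cor:polytope}
The matroid parity polytope is the set of vectors $x\geq 0$ such that
$$\sum_{e\in E}a_\cK(\ell_e)\,x_e\leq c(\cK)\qquad\text{for every flag tree $\cK$ on $W$.}$$
Adding the equation $\sum_e x_e=\frac12\dim W$ gives the convex hull of the parity bases, and in particular that of the spanning trees of a 3-graph.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main} with $w_e=a_\cK(\ell_e)$ shows that the inequalities hold on $P$. If $x\geq 0$ satisfies all of them, then the theorem gives $w\cdot x\leq\max_B w(B)$ for every integer vector $w$. Since $P$ is a rational polytope, $x\in P$.
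\end{proof}

Some small trees are already familiar. In listing a flag we omit its zero terms. A single node with flag $(W,X)$ gives Vande Vate's inequality $\sum_e\dim(\ell_e\cap X)x_e\leq\dim X$. A root with flag $(W)$ and one child with flag $(X)$ says that the lines inside $X$ have total value at most $\lfloor\frac12\dim X\rfloor$. For graphs these two cases contain the degree and odd set inequalities. A root with flag $(W,X)$ and children with flags $(X_i)$, where $X_i\supseteq X$, has
$$c(\cK)=\dim X+\sum_i\Big\lfloor\frac{\dim (X_i/X)}{2}\Big\rfloor,$$
and $a_\cK(\ell)\geq 1$ for each line that meets $X$ or lies in some $X_i$. This is the bound in Lov\'asz's formula.

\subsection{Validity of the inequalities}

An \emph{instance} $(S,K,w)$ consists of a set $S\subseteq E$, a flag $K$ with $\ell_e\subseteq K^0$ for all $e\in S$, and integer weights $w$. Its \emph{value} is
$$\nu(S,K,w)=\max\{w(B)-h_K(\spn{B}):\ B\subseteq S\text{ a matching}\},$$
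which is non-negative. A matching attaining the maximum is \emph{optimal}. When $K$ and $w$ are fixed we write $\nu(S)$. A flag tree $\cK$ \emph{covers} the instance if its root has flag $K$ and $a_\cK(\ell_e)\geq w_e$ for all $e\in S$. By $w-1$ we mean $w$ with every entry lowered by one.

\begin{lem}\label{lem:weak}
If $\cK$ covers $(S,K,w)$ then $\nu(S,K,w)\leq b(\cK)$.
\end{lem}

\begin{proof}
As $h_K(X\oplus X')\geq h_K(X)+h_K(X')$, the value is subadditive over partitions of $S$. We claim also that if $L$ interlaces $K$ and the lines of $S'\subseteq S$ lie in $L^0$, then
\begin{equation}\label{eq:step}
\nu(S',K,w)\leq\nu(S',L,w-1)+\lfloor r(K,L)/2\rfloor .
\end{equation}
Let $B\subseteq S'$ be a matching and $X=\spn{B}$. Its values in the two instances differ by $\delta=|B|+h_L(X)-h_K(X)$. We have $\delta\leq|B|$ since $L^j\subseteq K^j$, and
$$\delta+|B|=\sum_{j\geq0}\big(\dim (X\cap L^j)-\dim (X\cap K^{j+1})\big)\leq r(K,L).$$
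Hence $2\delta\leq r(K,L)$, which gives~\eqref{eq:step}.

Now assign each $e\in S$ to a node at which $a_\cK(\ell_e)$ is attained. If this node is the root then $\nu(\{e\})=0$. For a child $\beta$ of the root, let $S_\beta$ consist of the elements assigned to the subtree at $\beta$. This subtree covers $(S_\beta,K_\beta,w-1)$. The lemma follows from subadditivity,~\eqref{eq:step} and induction on the depth.
\end{proof}

Since $h_K(\spn{B})\leq h_K(W)=\sum_{j\geq1}\dim K^j$, the maximum in Theorem~\ref{thm:main} is at most the minimum.

\section{Pfaffians, lattices and optimal flag trees}\label{sec:proof}

\subsection{The lattice of an instance}

Fix an instance $(S,K,w)$. Let $\FF=F(y_e:e\in E)$, where the $y_e$ are indeterminates, and put $R=\FF[[z]]$ and $\widehat K=K^0\otimes_F\FF((z))$. A \emph{lattice} is a finitely generated $R$-submodule $N$ that spans $\widehat K$. Its dual $N^*$ consists of the linear functionals $k$ with $k(N)\subseteq R$, and $N^{**}=N$.

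Choose a basis $v_1,\ldots,v_q$ of $K^0$ and integers $\lambda_i\geq0$, the \emph{levels} of $K$, so that $K^j$ is spanned by the $v_i$ with $\lambda_i\geq j$. Let $\Lambda$ be the lattice with basis $z^{-\lambda_i}v_i$. It is generated by the spaces $z^{-j}K^j$ for $j\geq0$. For a subspace $X\subseteq K^0$ put
$$\gr X=\bigoplus_{j\geq0}\big((X\cap K^j)+K^{j+1}\big)/K^{j+1}.$$
Then $\Lambda/z\Lambda=\gr K^0\otimes_F\FF$. We denote reduction modulo $z$ by a bar, and identify a subspace of $\gr K^0$ with its $\FF$-span. Take a basis of $X$ adapted in the same way to the spaces $X\cap K^j$, and scale it by the corresponding powers of $z$. The result lies in $\Lambda$ and reduces to a basis of $\gr X$. So if $\omega$ is the exterior product of a basis of $X$, then $z^{-h_K(X)}\omega$ lies in the exterior algebra $\bigwedge\Lambda$ and reduces to the exterior product of a basis of $\gr X$.

The \emph{socle} of a lattice $N\supseteq\Lambda$ is the subspace $\soc N=(zN\cap\Lambda)/z\Lambda$ of $\Lambda/z\Lambda$. Multiplication by $z$ identifies with $\soc N$ the part of $N/\Lambda$ that is killed by $z$. Hence $N/\Lambda$ is cyclic if and only if $\dim\soc N\leq1$, and a sum of modules $N_i/\Lambda$ is direct if and only if the sum of their socles is direct.

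We need to keep track of the indeterminates that a lattice involves. The $\FF$-spaces $\Lambda/z\Lambda$ and $\widehat K/\Lambda$ have bases $z^{-\lambda_i}v_i$ and $z^{-\lambda_i-j}v_i$ ($j\geq1$). A finite-dimensional subspace of either is \emph{defined over} $D\subseteq E$ if it is spanned by vectors with coordinates in $F(y_e:e\in D)$. A lattice $N\supseteq\Lambda$ is defined over $D$ if $N/\Lambda$ is. Subspaces and lattices defined over $\emptyset$, and vectors with coordinates in $F$, are called \emph{constant}. We shall use three elementary facts.
\begin{enumerate}
\item[(D1)] Being defined over $D$ is preserved by sums, intersections and socles.
\item[(D2)] A subspace defined over $D$ and over $D'$ is defined over $D\cap D'$.
\item[(D3)] If $X\subseteq X'$ are defined over disjoint sets $D$ and $D'$ respectively, then there is a constant subspace between them.
\end{enumerate}
The first is linear algebra over a subfield, and the second follows from the uniqueness of the reduced echelon form. For the third, span $X$ by vectors that are polynomials in the $y_e$ with $e\in D$. Their coefficient vectors satisfy the linear equations of $X'$, since these equations do not involve those indeterminates. The span of the coefficient vectors is the required subspace.

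A bivector $A\in\bigwedge^2\widehat K$ acts on functionals by the rule $(a\wedge b)k=k(a)b-k(b)a$. If $A=\sum_i a_i\wedge b_i$, put $\exp A=\prod_i(1+a_i\wedge b_i)$. In any characteristic this depends only on $A$: its coordinates are the principal sub-Pfaffians of the matrix of $A$. Writing $\iota_k$ for contraction with $k$, the product rule gives $\iota_k\exp A=Ak\wedge\exp A$. The \emph{order} of an element $\xi\in\bigwedge\widehat K$ is the least $d$ with $z^d\xi\in\bigwedge\Lambda$, or $-\infty$ if $\xi=0$.

Let $\omega_e$ be the exterior product of a basis of $\ell_e$. For $e\in S$ and $J\subseteq S$ define
$$A_e=z^{-w_e}\omega_e,\qquad A_J=\sum_{e\in J}y_eA_e,\qquad M_J=\Lambda+A_J\Lambda^* .$$
The lattice $M_J$ is defined over $J$, and $M_J^*=\{k\in\Lambda^*:A_Jk\in\Lambda\}$. By the normal form for alternating matrices over a discrete valuation ring, $\Lambda$ has a basis $f_1,\ldots,f_q$ with
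\begin{equation}\label{eq:normal}
A_J=\sum_{i=1}^s z^{-d_i}f_{2i-1}\wedge f_{2i}+A_0,
\end{equation}
where each $d_i\geq1$ and $A_0$ is an $R$-linear combination of the $f_i\wedge f_j$ with $i,j>2s$. Then $M_J$ has a basis consisting of $z^{-d_i}f_{2i-1}$ and $z^{-d_i}f_{2i}$ for $i\leq s$, and $f_j$ for $j>2s$. In particular $\soc M_J$ is spanned by $\bar f_1,\ldots,\bar f_{2s}$, and the image of $M_J^*$ in $\Lambda^*/z\Lambda^*$ is the annihilator of $\soc M_J$.

\begin{lem}\label{lem:dict}
The following hold for the instance $(J,K,w)$.
\begin{enumerate}[(i)]
\item The value $\nu(J)$ is the order of $\exp A_J$. It equals $\sum_i d_i$, which is half the length of $M_J/\Lambda$. The least size of an optimal matching is $s$.
\item A constant vector lies in $\soc M_J$ if and only if it lies in $\gr\spn{B}$ for every optimal $B$, and if and only if it does so for every optimal $B$ of size $s$.
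\item The smallest constant subspace containing $\soc M_J$ is the sum of the spaces $\gr\spn{B}$ over optimal $B$ of size $s$.
\end{enumerate}
\end{lem}

\begin{proof}
With $y^B=\prod_{e\in B}y_e$ and $\omega_B=\bigwedge_{e\in B}\omega_e$ we have
$$\exp A_J=\sum_{B\subseteq J\text{ a matching}}y^Bz^{-w(B)}\omega_B.$$
The term of $B$ has order $w(B)-h_K(\spn{B})$, and terms with different monomials $y^B$ do not cancel. So the order of $\exp A_J$ is $\nu(J)$. Expanding~\eqref{eq:normal} instead shows that it is $\sum_i d_i$. Comparing leading coefficients gives
$$\sum_{B\text{ optimal}}y^B\,\theta_B=\bar f_1\wedge\cdots\wedge\bar f_{2s}\wedge\exp\bar A_0,$$
where $\theta_B$ is the exterior product of a constant basis of $\gr\spn{B}$. The part of least exterior degree is $\varphi=\bar f_1\wedge\cdots\wedge\bar f_{2s}$. This proves (i). A vector has zero exterior product with the right-hand side if and only if it has zero product with $\varphi$, that is, if and only if it lies in $\soc M_J$. A subspace $Y$ contains $\soc M_J$ if and only if $\varphi\in\bigwedge Y$. For constant vectors and subspaces these conditions can be tested one monomial at a time, which gives (ii) and (iii).
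\end{proof}

\subsection{Reduced instances and tame lines}

The instance $(J,K,w)$ is \emph{reduced} if $\soc M_J$ contains no non-zero constant vector. For graphs this corresponds to no vertex being covered by every optimal matching. The next lemma supplies the flag at the root of our tree.

\begin{lem}\label{lem:root}
For each $w\in\mathbb{Z}^E$ there is a flag $K$ with $K^0=W$ such that $(E,K,w)$ is reduced and $h_K(W)+\nu(E,K,w)$ is the largest weight of a matching.
\end{lem}

\begin{proof}
The flag $(W,0,0,\ldots)$ has the second property. Among flags with $K^0=W$ that have it, choose one with $h_K(W)$ largest. This is possible as values are non-negative. Suppose the instance is not reduced. By Lemma~\ref{lem:dict}(ii) the graded spaces $\gr\spn{B}$, for $B$ optimal, have a non-zero homogeneous vector in common, say the class of $v\in K^j\setminus K^{j+1}$. Replace $K^{j+1}$ by $K^{j+1}+Fv$. Every height grows by $0$ or $1$, and the heights of $W$ and of the spans of all optimal matchings grow by $1$. So the value falls by exactly $1$, contrary to the choice of $K$.
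\end{proof}

We call $e\in S$ \emph{tame} for $J$ if $A_eM_J^*\subseteq M_J$. Observe that
\begin{equation}\label{eq:tame}
\text{if $A_e=a\wedge m$ with $a\in\Lambda$ and $m\in M_J$, then $A_eM_J^*\subseteq\Lambda+Rm$,}
\end{equation}
so that such an $e$ is tame.

\begin{lem}\label{lem:tame}
If $\nu(J\cup\{e\})=\nu(J)$, and in particular if $e\in J$, then $e$ is tame for~$J$.
\end{lem}

\begin{proof}
The element $A_e\wedge\exp A_J$ is the coefficient of $y_e$ in $\exp A_{J\cup\{e\}}$, so it has order at most $\nu(J)$. For $k\in M_J^*$ define $D_k\xi=\iota_k\xi-A_Jk\wedge\xi$. Since $k\in\Lambda^*$ and $A_Jk\in\Lambda$, the operator $D_k$ does not raise orders. It satisfies $D_k(\xi\wedge\exp A_J)=\iota_k\xi\wedge\exp A_J$. Hence, for $k,k'\in M_J^*$,
$$D_{k'}D_k(A_e\wedge\exp A_J)=k'(A_ek)\exp A_J$$
has order at most $\nu(J)$. As $\exp A_J$ has order exactly $\nu(J)$, we get $k'(A_ek)\in R$. Thus $A_ek\in M_J^{**}=M_J$.
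\end{proof}

\subsection{Construction of the tree}

The case $J=S$ of the following result is enough for Theorem~\ref{thm:main}. The general case is needed in Section~\ref{sec:faces}.

\begin{prop}\label{prop:tree}
Let $(S,K,w)$ be an instance and $J\subseteq S$. Suppose that $(J,K,w)$ is reduced and that every $e\in S$ is tame for $J$. Then $(S,K,w)$ is covered by a flag tree $\cK$ with $b(\cK)=\nu(J)$.
\end{prop}

\begin{proof}
We use induction on $|S|+\nu(J)$. Put $g_e=w_e-h_K(\ell_e)$. If $g_e\leq0$ then $e$ is covered at the root, and $A_e\in\bigwedge^2\Lambda$, so that deleting $e$ from $S$ and $J$ does not change $M_J$. If $S$ is empty the root alone will do. We may therefore assume that $S\neq\emptyset$ and that $g_e\geq1$ for all $e\in S$.

Write $M=M_J$ and $Z=\soc M$, and keep the notation of~\eqref{eq:normal}. For $e\in S$ we have $A_e=z^{-g_e}p\wedge p'$, where $p,p'\in\Lambda$ reduce to a basis of $\gr\ell_e$. The lattice
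$$M_e=\Lambda+A_e\Lambda^*=\Lambda+z^{-g_e}(Rp+Rp')$$
is constant and has socle $\gr\ell_e$. Since $(J,K,w)$ is reduced, $\gr\ell_e\not\subseteq Z$. So some $k\in M^*$ takes a unit value on $p$ or $p'$. We can then find a basis $a_e,u_e$ of $Rp+Rp'$ with $a_e\wedge u_e=p\wedge p'$, $k(a_e)=1$ and $k(u_e)=0$. Put $m_e=z^{-g_e}u_e=A_ek$. By tameness,
\begin{equation}\label{eq:am}
A_e=a_e\wedge m_e,\qquad a_e\in\Lambda,\qquad \bar a_e\in\gr\ell_e,\qquad m_e\in M .
\end{equation}
Let $N_e=\Lambda+Rm_e$, so that $N_e\subseteq M$ and $N_e/\Lambda$ has length $g_e$. In particular $s\geq1$ and $J\neq\emptyset$.

The module $(M+M_e)/M$ is cyclic, being generated by $z^{-g_e}a_e$. So $Z$ has codimension at most one in $\soc(M+M_e)$. It follows that
$$Z_e:=\soc(M+M_e)=Z+\gr\ell_e$$
has dimension $2s+1$. Partition $S$ into \emph{classes}, putting $e$ and $f$ in the same class if $Z_e=Z_f$, and write $Z_C$ for the common subspace of a class $C$.

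\medskip

{\sc Claim 1.} For each class $C$, the space $Z_C$ is defined over $J\setminus C$. If there are at least two classes, then $N_e$ is defined over $J\cap C$ for each $e\in C$.

\medskip

\textit{Proof of Claim 1.} For $f\in J$ we have $M+M_f=M_{J-f}+M_f$, so this lattice and its socle $Z_f$ are defined over $J-f$. Let $e$ be in a different class from $f$, and consider $N=(M+M_f)\cap M_e$. It contains $N_e$. Its socle lies in $Z_f\cap\gr\ell_e$, which is a proper subspace of $\gr\ell_e$. Hence $N/\Lambda$ is cyclic, and as it is killed by $z^{g_e}$ it has length at most $g_e$. Therefore $N_e=N$, and $N_e$ is defined over $J-f$.

If the class of $e$ were disjoint from $J$, then (D2) would make $\soc N_e$ a non-zero constant subspace of $Z$. So every class meets $J$, and both statements follow from (D2). \hspace*{\fill}$\Box$

\medskip

{\sc Claim 2.} Suppose that for each class $C$ we are given a lattice $G_C$ defined over $J\cap C$, with $\Lambda\subseteq G_C\subseteq M$. Then the sum of the modules $G_C/\Lambda$ is direct.

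\medskip

\textit{Proof of Claim 2.} We may assume that there are at least two classes. Fix one of them, $C$. We have $\soc G_C\subseteq Z\subseteq Z_C$, so by Claim~1 and (D3) there is a constant subspace $X$ with $\soc G_C\subseteq X\subseteq Z_C$. For any other class $C'$ we have $Z_C\cap Z_{C'}=Z$, and so $X\cap Z=X\cap Z_{C'}$ is defined over $J\setminus C'$. By (D2), $X\cap Z$ is defined over $J\cap C$. It contains
$$X\cap\sum_{C'\neq C}\soc G_{C'},$$
which is defined over $J\setminus C$. By (D3) this last space lies in a constant subspace of $Z$, and so it is zero. Thus the sum of the socles is direct. \hspace*{\fill}$\Box$

\medskip

Suppose first that there are at least two classes. By the two claims, the lattices $N_C=\sum_{e\in C}N_e$ have direct sum modulo $\Lambda$. Let $k\in M^*$. By~\eqref{eq:tame} we have $A_{J\cap C}\,k\in N_C$ for each $C$, while
$$\sum_C A_{J\cap C}\,k=A_Jk\in\Lambda .$$
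So each $A_{J\cap C}\,k$ lies in $\Lambda$. This says that $M^*\subseteq M_{J\cap C}^*$, that is, $M_{J\cap C}\subseteq M$. Claim~2 now applies to the lattices $M_{J\cap C}+N_C$. Since $M\subseteq\sum_C M_{J\cap C}$, we conclude that
$$M/\Lambda=\bigoplus_C M_{J\cap C}/\Lambda\qquad\text{and}\qquad N_C\subseteq M_{J\cap C}.$$
By Lemma~\ref{lem:dict}(i), $\nu(J)=\sum_C\nu(J\cap C)$. Each $(J\cap C,K,w)$ is reduced, because $\soc M_{J\cap C}\subseteq Z$. Each $e\in C$ is tame for $J\cap C$, by~\eqref{eq:tame}. Induction gives a flag tree for every class, and identifying their roots gives the required tree.

Suppose now that there is just one class, and write $Y$ for its subspace. By Claim~1, $Y$ is constant. Its hyperplane $Z$ is not, so $Y$ is the smallest constant subspace containing $Z$. By Lemma~\ref{lem:dict}(iii) it is graded. Hence $Y=\bigoplus_{j\geq0}L^j/K^{j+1}$ for a flag $L$ that interlaces $K$, and $r(K,L)=2s+1$. As $\gr\ell_e\subseteq Y$, all lines of $S$ lie in $L^0$. We show that $(S,L,w-1)$ and $J$ satisfy the hypotheses of the proposition, and that
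\begin{equation}\label{eq:drop}
\nu(J,L,w-1)=\nu(J,K,w)-s .
\end{equation}
This will complete the proof, for we can place the tree given by induction below a new root with flag $K$, and this adds $\lfloor r(K,L)/2\rfloor=s$ to $b$.

Let $\Lambda'$ be the preimage of $Y$ in $\Lambda$. It is the direct sum of the lattice belonging to the flag $L$ and the $R$-span of $zX$, where $X$ is a complement of $L^0$ in $K^0$. The bivectors of the new instance are the $zA_e$, and they do not involve the second summand. We may therefore carry out the computation in $\Lambda'$, using the lattice $M'=\Lambda'+zA_J\Lambda'^*$.

Choose the basis in~\eqref{eq:normal} so that $\bar f_{2s+1}\in Y$. Then $\Lambda'$ has basis
$$f_1,\ldots,f_{2s+1},\ zf_{2s+2},\ldots,zf_q .$$
Let $k$ and $k'$ be the coordinate functionals of $f_i$ and $f_j$ in $\Lambda$, where $i,j>2s+1$. They lie in $M^*$ and vanish modulo $z$ on $Y$. By~\eqref{eq:am},
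$$k'(A_ek)=k(a_e)k'(m_e)-k(m_e)k'(a_e)\in zR$$
for every $e$. So the coefficient of $f_i\wedge f_j$ in $A_0$ lies in $zR$ whenever $i,j>2s+1$, and therefore $zA_0\in\bigwedge^2\Lambda'$.

Thus multiplying~\eqref{eq:normal} by $z$ gives a normal form for $zA_J$ with respect to $\Lambda'$, with exponents $d_i-1$, the terms with $d_i=1$ joining $zA_0$. This proves~\eqref{eq:drop}. The new socle is spanned by the classes of the $f_{2i-1},f_{2i}$ with $d_i\geq2$. The natural map $\Lambda'/z\Lambda'\to\Lambda/z\Lambda$ sends it injectively into $Z$, and sends constant vectors to constant vectors. So $(J,L,w-1)$ is reduced. Finally, the bases of $M$ and $M'$ show that $zM\subseteq M'$. Hence $zA_e=a_e\wedge zm_e$ with $a_e\in\Lambda'$ and $zm_e\in M'$, and every $e\in S$ is again tame by~\eqref{eq:tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K$ as in Lemma~\ref{lem:root}. By Lemma~\ref{lem:tame}, Proposition~\ref{prop:tree} applies with $J=S=E$. The resulting tree has $c(\cK)=h_K(W)+\nu(E,K,w)$, which is the largest weight of a matching. The other inequality was proved in Section~\ref{sec:flag}.
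\end{proof}

Lemmas~\ref{lem:weak} and~\ref{lem:tame} and Proposition~\ref{prop:tree} also show that new lines can be tested one at a time against a reduced instance.

\begin{cor}\label{cor:single}
Let $(S,K,w)$ be an instance and $J\subseteq S$. If $(J,K,w)$ is reduced and $\nu(J\cup\{e\})=\nu(J)$ for every $e\in S$, then $\nu(S)=\nu(J)$.
\end{cor}

\section{Facets and faces}\label{sec:faces}

\subsection{Facets with large coefficients}

The matching polytope of a graph is described by inequalities with coefficients $0$ and $1$. For the forests of a 3-graph the situation is very different. Let $\phi_0=\phi_1=1$ and $\phi_i=\phi_{i-1}+\phi_{i-2}$ be the Fibonacci numbers.

\begin{thm}\label{thm:fib}
For each $k\geq2$ there is a 3-graph on $4k+2$ vertices for which $P$ has a facet whose set of coefficients is $\{\phi_0,\ldots,\phi_k\}$.
\end{thm}

\begin{proof}
Take vertices $o$ and $d$, vertices $p_i,d_i$ for $0\leq i\leq k$, and vertices $a_i,b_i$ for $2\leq i\leq k$. The triples and their coefficients are as follows.
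$$\begin{array}{c|cccccc}
\text{name}&\pi_i&\sigma&\alpha_i&\beta_i&\gamma_i&\delta_i\\ \hline
\text{triple}&o\,d_ip_i&d\,p_0p_1&o\,a_ib_i&o\,b_ip_{i-1}&a_ip_{i-1}p_i&a_ib_ip_{i-2}\\
\text{coefficient}&\phi_i&1&\phi_{i-2}&\phi_i&\phi_i&\phi_{i-2}
\end{array}$$
The right-hand side is $c=\sum_{i=0}^k\phi_i+\sum_{i=2}^k\phi_{i-2}$.

To see that the inequality is valid, charge a pair of vertices $\phi_i$ for each $p_i$ that it contains, and a further $\phi_{i-2}$ if it lies in $\{a_i,b_i,p_{i-1}\}$. Disjoint pairs have total charge at most $c$. Every pair that lies in a triple and avoids $o$ is charged at least the coefficient of that triple. Given a forest, root each component, at $o$ where possible. The pairs of children are disjoint and avoid $o$, so the inequality holds.

Let $B$ consist of all the $\pi_i$ and $\alpha_i$, and put $B_i=B-\alpha_i-\pi_{i-1}+\beta_i$. These are forests that attain equality, and so are $B-\pi_0+\sigma$, $B-\pi_1+\sigma$ and
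$$B-\alpha_i+\delta_i,\qquad B_i-\pi_{i-2}+\delta_i,\qquad B_i-\beta_i+\gamma_i,\qquad B_i-\pi_i+\gamma_i .$$
A weight function $u$ that is constant on these forests satisfies $u(\pi_0)=u(\sigma)=u(\pi_1)$ and
$$u(\alpha_i)=u(\delta_i)=u(\pi_{i-2}),\qquad u(\pi_i)=u(\gamma_i)=u(\beta_i)=u(\alpha_i)+u(\pi_{i-1}).$$
So $u$ is a multiple of the given coefficient vector, and the inequality defines a facet.
\end{proof}

\subsection{The codimension of a face}

The \emph{support} of a face of $P$ is the union of the matchings that are its vertices. A flag tree can involve a great many subspaces. Nevertheless, a face is cut out on its support by few independent equations.

\begin{thm}\label{thm:face}
If $\Phi$ is a non-empty face of $P$ with support $E'$, then
$$\dim\Phi\geq|E'|-\tfrac32\dim W .$$
\end{thm}

\begin{proof}
We may assume that $E'=E$. The weight vectors whose maximum over $P$ is attained on all of $\Phi$ form a rational cone of dimension $|E|-\dim\Phi$. It is enough to cover the integer points of this cone by finitely many subspaces of dimension at most $\frac32\dim W$.

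Let $w$ be such a point. Take $K$ as in Lemma~\ref{lem:root}, with levels $\lambda_1,\ldots,\lambda_q$, where $q=\dim W$. Let $d_1,\ldots,d_s$ be the exponents in~\eqref{eq:normal} for $J=E$, so that $s\leq q/2$. For an integer $\tau\geq0$ consider the instance $I_\tau=(E,K,w-\tau)$. Its bivector is $z^\tau A_E$. So it is reduced, its value is $\nu_\tau=\sum_i\max(d_i-\tau,0)$, and its smallest optimal matchings have size $s_\tau=|\{i:d_i>\tau\}|$. Since $\nu_{\tau+1}=\nu_\tau-s_\tau$, these smallest matchings are also optimal for $I_{\tau+1}$.

Let $E_\tau$ be the union of the optimal matchings of $I_\tau$. Each vertex $B$ of $\Phi$ is optimal for $I_0$, because $w(B)-h_K(\spn{B})\geq w(B)-h_K(W)=\nu_0$. Thus $E_0=E$, while $E_\tau$ is empty for large $\tau$. Fix $e\in E$, let $\tau=\tau(e)$ be largest with $e\in E_\tau$, and put $J=E_{\tau+1}$. The set $J$ contains all the smallest optimal matchings of $I_\tau$. So $(J,K,w-\tau)$ has value $\nu_\tau$, and it is reduced by Lemma~\ref{lem:dict}(ii).

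We claim that $I_\tau$ has an optimal matching $B_e$ with $e\in B_e\subseteq J+e$. If not, raise the weight of $e$ by one. The hypothesis of Corollary~\ref{cor:single} then holds with $S=E$, so the value of $I_\tau$ is unchanged. This is absurd, as $e$ was in an optimal matching.

Since $e\notin J$ we have $|B_e|>s_\tau$. If $\tau\geq1$ then $s_{\tau-1}=\nu_{\tau-1}-\nu_\tau\geq|B_e|>s_\tau$. Hence $\tau\in\{0,d_1,\ldots,d_s\}$. The optimality of $B_e$ says that
$$w(B_e)=\tau|B_e|+h_K(\spn{B_e})+\sum_{i:\,d_i>\tau}(d_i-\tau).$$
The height of any subspace is the sum of some of the levels. So the right-hand side is a linear form in $\lambda_1,\ldots,\lambda_q,d_1,\ldots,d_s$, with integer coefficients bounded in terms of $q$. Every other element $f$ of $B_e$ has $\tau(f)>\tau(e)$, so these equations, one for each $e$, form a unitriangular system for $w$. There are only finitely many such systems, and each confines $w$ to a subspace of dimension at most $q+s\leq\frac32q$.
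\end{proof}

\section{Counting parity bases and spanning trees}\label{sec:count}

\subsection{A bound of van der Waerden type}

For $x\in[0,1]^E$ put $\eta(x)=\sum_e x_e\log(1/x_e)$, where terms with $x_e=0$ are zero. The maximum principle in the next proof follows the argument given for graphs in~\cite{OAI}. The new ingredient is Theorem~\ref{thm:face}.

\begin{thm}\label{thm:entropy}
Suppose that $\dim W=2n$ and that the number $N$ of parity bases is positive. Then
$$\max_{x\in Q}\eta(x)-2n\ \leq\ \log N\ \leq\ \max_{x\in Q}\eta(x)+n .$$
\end{thm}

\begin{proof}
Put $\eta'(x)=\eta(\mathbf{1}-x)$. On $Q$ we have $\eta'(x)\leq\sum_e x_e=n$. If $x$ is the mean of a uniformly random parity base, then $\log N\leq\eta(x)+\eta'(x)$ by subadditivity of entropy. This gives the upper bound.

For $x\in Q$ let $\Ent(x)\leq\log N$ be the largest entropy of a random parity base with mean $x$. This function is concave and upper semicontinuous on a polytope, and hence continuous. We use the following standard facts on exponential families (see~\cite[Chapter~3]{WJ}). On the relative interior of a face $\Phi$ the function $\Ent$ is smooth. The covariance matrix $\Sigma$ of the maximizing distribution is non-singular on the direction space of $\Phi$, and there the Hessian of $\Ent$ is $-\Sigma^{-1}$.

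Fix $\kappa>2$ and let $x$ maximize $g=\eta-\kappa\eta'-\Ent$ on $Q$. Suppose that $x$ lies in the relative interior of a face $\Phi$ of positive dimension. Let $E'=\{e:0<x_e<1\}$ and $n'=\sum_{e\in E'}x_e>0$. For each $u$ in the direction space of $\Phi$, the second derivative of $g$ along $u$ is
$$-\sum_{e\in E'}\frac{u_e^2}{x_e}+\kappa\sum_{e\in E'}\frac{u_e^2}{1-x_e}+u^{\mathsf T}\Sigma^{-1}u\leq0 .$$
Take $u=\xi-x$, where $\xi$ is the incidence vector of the maximizing random base, and take expectations. As $u_e$ has variance $x_e(1-x_e)$, we obtain
$$\dim\Phi\leq|E'|-(1+\kappa)n' .$$
Now factor out of $W$ the span of the lines with $x_e=1$. The quotient has dimension $2n'$, the lines of $E'$ remain lines in it, and $\Phi$ becomes a face of their matroid parity polytope with support $E'$. Theorem~\ref{thm:face} gives $\dim\Phi\geq|E'|-3n'$, a contradiction.

So $g$ is largest at a vertex, where it vanishes. Letting $\kappa$ tend to $2$ we find that $\log N\geq\eta(x)-2\eta'(x)\geq\eta(x)-2n$ for all $x\in Q$.
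\end{proof}

\begin{cor}
A Steiner triple system on $v$ points has at least $(v/3\ee^2)^{(v-1)/2}$ spanning trees.
\end{cor}

\begin{proof}
The triples through any one point form a spanning tree. The average of these $v$ trees is the point of $Q$ with all coordinates equal to $3/v$.
\end{proof}

\subsection{3-graphs with given minimum multiplicity}

Throughout this subsection $H=(V,\Delta)$ has an odd number of vertices and every pair has positive multiplicity. Goodall and de Mier showed that $H$ then has a spanning tree. To apply Theorem~\ref{thm:entropy} we need a spanning tree that largely avoids a given set of triples, and so we need ways of enlarging a tree while changing little of it.

Let $U$ be a subtree of a tree $T$, and root $T$ in $U$. The \emph{branch} of a triple consists of that triple and all the triples below it. A \emph{limb} of $U$ in $T$ is the branch of a triple outside $U$ whose parent is in $V(U)$.

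\begin{lem}\label{lem:extend}
Let $U$ be a tree in $H$.
\begin{enumerate}[(i)]
\item For each $u\notin V(U)$ there is a tree whose vertex set consists of $V(U)$, $u$ and at most three other vertices.
\item Suppose that $U$ is a subtree of a non-spanning tree $T$, and that each limb has at most $\mu$ triples. Then there is a tree $T'$ with $|T|+1$ triples, and a subtree $U'$ with at most $|U|+2\mu+1$ triples, such that every limb of $U'$ in $T'$ is a limb of $U$ in $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Say that a vertex $u\notin V(U)$ is \emph{tied} to $U$ if each $a\in V(U)$ lies in a triple $uai$ with $i\in V(U)$. The following claim is the exchange argument from the existence proof in~\cite{GM}.

\medskip

{\sc Claim.} If $u$ is tied to $U$, then $V(U)+u-b$ is the vertex set of a tree for some $b\in V(U)$.

\medskip

\textit{Proof of the claim.} The hypothesis implies that $U$ has a triple. Take a triple with two vertices $a,a'$ that lie in no other triple of $U$. If $H$ has a triple consisting of $u$, one of $a,a'$, and a vertex of $V(U)\setminus\{a,a'\}$, we exchange the two triples. If not, then $uaa'$ is a triple and $u$ is tied to the tree obtained by removing $a$ and $a'$. We apply induction to this tree and then add $uaa'$. \hspace*{\fill}$\Box$

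\medskip

For (i), put $D=V(U)+u$ and call $a\in D$ \emph{free} if $D-a$ is the vertex set of a tree. Thus $u$ is free. If some triple contains a free vertex and has exactly two vertices in $D$, we add it to the corresponding tree. Suppose there is no such triple. Then $u$ is tied to $U$, so there is a second free vertex $b$. For each $p\notin D$ there are triples $upp'$ and $bpp''$, and necessarily $p',p''\notin D$. If these can be chosen with $p'\neq p''$, we add both to $U$. Otherwise each $p\notin D$ lies in exactly one triple with $u$, and these triples pair off the vertices of $V\setminus D$. This is impossible, as $|V\setminus D|$ is odd.

For (ii), suppose first that some triple has exactly one vertex in $V(T)$. We add it to $T$. We add it to $U$ as well, together with the limb containing that vertex if the vertex is not in $U$. So assume that there is no such triple. At least two vertices lie outside $T$, so there is a triple $uvv'$ disjoint from $V(T)$.

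Say that $u$ \emph{splits} a triple of $T\setminus U$ if some triple through $u$ contains exactly one of its children. Suppose this happens, and choose a split triple $t$ with no split triple below it. Let $a,a'$ be its children, and let $uai$ be a triple with $i\neq a'$. Then $i\in V(T)$, and by the choice of $t$ the vertex $i$ is not a child of any triple in the branch of $t$. For each triple below $t$, with children $c,c'$, the set $ucc'$ is a triple of $H$. Replace the branch of $t$ by $uai$, the triples $ucc'$, and $uvv'$. This gives a tree $T'$ with $|T|+1$ triples. Let $U'$ be what is left of $T'$ on removing those limbs of $U$ in $T$ in which neither $a$ nor $i$ is a child. It has at most $|U|+2\mu+1$ triples. The same argument applies if $v$ splits a triple.

If neither $u$ nor $v$ splits a triple, then both are tied to $U$. The claim gives a tree on $V(U)+u-b$, and there is a triple $vbi$ with $i\in V(U)$. Together they form a tree $U'$ on $V(U)+u+v$, to which we attach all the limbs.
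\end{proof}

We also need a simple case of a theorem of Duke and Erd\H{o}s~\cite{DE}.

\begin{lem}\label{lem:star}
A 3-graph on $k$ vertices with more than $4s^2k$ triples contains a star with $s$ triples.
\end{lem}

\begin{proof}
Suppose not. For each vertex $a$ choose a maximal star with centre $a$, and draw an arrow from $a$ to each of its other vertices, of which there are fewer than $2s$. In any triple, each vertex sends an arrow to another. Hence the three vertices lie on a directed path of length two. There are at most $4s^2k$ such paths.
\end{proof}

\begin{thm}\label{thm:mult}
There is an absolute constant $c>0$ such that every 3-graph on $2n+1\geq3$ vertices in which each pair has multiplicity at least $m\geq1$ has at least $(cmn)^n$ spanning trees.
\end{thm}

\begin{proof}
There is a spanning tree by Lemma~\ref{lem:extend}(i), and $m<2n$, so we may assume that $n$ is large. Let $x$ maximize $\eta$ on $Q$. Differentiating in the direction of a spanning tree $T$ shows that $x_t>0$ for all $t\in T$ and that $\eta(x)\geq\sum_{t\in T}\log(1/x_t)$. By Theorem~\ref{thm:entropy} it suffices to find a spanning tree with
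\begin{equation}\label{eq:goal}
\sum_{t\in T}\log(1/x_t)\geq n\log(mn)-O(n).
\end{equation}

Put $\mu=\lceil\log^4n\rceil$. Starting from a single vertex, we grow a tree $T$ with a subtree $U$ whose limbs have at most $\mu$ triples each. Let $X$ be the current set of vertices outside $T$, and $k=|X|$. Call a triple \emph{light} if $x_t\leq24n/(mk^2)$. As $\sum_t x_t=n$, at most $mk^2/24$ triples are not light, and so at most $k^2/8$ pairs lie in no light triple. While $k>\sqrt n$, at least $k^2/3$ pairs of $X$ therefore lie in a light triple, and we take one of two steps.

\begin{enumerate}[(a)]
\item Suppose that at least $k^2/6$ pairs of $X$ lie in a light triple whose third vertex is in $T$. At least $k/12$ of these pairs are disjoint, and we add one such triple to $T$ for each of them. We then move into $U$ every triple whose branch has more than $\mu$ triples.
\item Otherwise $X$ contains at least $k^2/18$ light triples. By Lemma~\ref{lem:star} some $\lfloor\sqrt k/9\rfloor$ of them form a star, with centre $u$ say. Replace $U$ by the tree given by Lemma~\ref{lem:extend}(i), which has at most three new vertices besides $u$. Attach to it the old limbs and the triples of the star that avoid these vertices.
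\end{enumerate}

Step (b) returns at most $6\mu$ vertices to $X$. Since $\sqrt k>n^{1/4}$, it lowers $k$ by at least $\sqrt k/9$ overall, and so it is taken $O(\sqrt n)$ times. Step (a) lowers $k$ by at least $k/6$, and so it is taken $O(\log n)$ times. In particular the limbs always have depth $O(\log n)$. Branches at the same depth are disjoint, so each step (a) moves $O(n\log n/\mu)$ triples into $U$. Each step (b) enlarges $U$ by at most two triples. Once $k\leq\sqrt n$, we apply Lemma~\ref{lem:extend}(ii) until $T$ is spanning. At the end
$$|U|=O(n\log^2n/\mu+\mu\sqrt n)=O(n/\log^2n).$$

Every triple of $T\setminus U$ was light when it was added. Let $k_1\leq k_2\leq\cdots$ be the values of $k$ at which these triples were added. The $2i$ children of the first $i$ of them either belonged to $X$ when $k=k_i$, or were returned to $X$ later. Hence $2i\leq k_i+O(\mu\sqrt n)$, and $k_i\geq i$ for all but $O(\mu\sqrt n)$ indices $i$. All terms on the left of~\eqref{eq:goal} are non-negative, and $|\log(mi^2/24n)|=O(\log n)$ for $1\leq i\leq n$. Therefore
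$$\sum_{t\in T}\log(1/x_t)\geq\sum_{i=1}^n\log\frac{mi^2}{24n}-O\Big(\frac{n}{\log n}\Big)=n\log(mn)-O(n),$$
as required.
\end{proof}

Theorem~\ref{thm:mult} is sharp up to the value of $c$, for every $m<2n$. Choosing $m$ triples through each pair gives a 3-graph with at most $mn(2n+1)$ triples, and so with at most $(\ee m(2n+1))^n$ forests.

The second problem in~\cite[Section~7]{GM} also allows the bound to depend on the minimum degree $d$. This gains nothing beyond the value of $c$ when $d=O(n^2/\log^2n)$. Indeed, add to the last example all triples with at least two vertices in a fixed set of size $p=O(n/\log n)$. The minimum degree becomes at least $\binom p2$. A forest contains fewer than $p$ of the new triples, so the upper bound grows by a factor $n^{O(p)}=\ee^{O(n)}$.

\section{Some open problems}\label{sec:open}

For a 3-graph we may take $F$ to have two elements, so that the subspaces in a flag tree are families of even sets of vertices closed under symmetric difference. The subspaces spanned by pairs correspond to partitions of the vertex set.

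\begin{problem}
Do flag trees made from partitions suffice to describe the convex hull of the spanning trees of a 3-graph?
\end{problem}

A spanning tree of a Steiner triple system is determined by its pairs of children, so there are at most $(2n-1)!!$ of them on $2n+1$ points. Thus the constant in Theorem~\ref{thm:mult} is at most $2/\ee$.

\begin{problem}
Does Theorem~\ref{thm:mult} hold with $c=2/\ee-o(1)$ as $n\to\infty$?
\end{problem}

The definition of a flag tree and the proof of Lemma~\ref{lem:weak} use only the lattice of subspaces, whereas Section~\ref{sec:proof} relies on Pfaffians and hence on commutativity.

\begin{problem}
Does Theorem~\ref{thm:main} hold over skew fields, and has it an analogue for algebraic matroids?
\end{problem}

\end{document}
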